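\documentclass[11pt]{amsart}
\usepackage{amsthm,amssymb,mathtools}
\usepackage[T1]{fontenc}
\usepackage{fullpage}
\allowdisplaybreaks

\newtheorem{mainthm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\def\bR{\mathbb{R}}
\def\cE{\mathcal{E}}
\def\cF{\mathcal{F}}
\def\cM{\mathcal{M}}
\def\cN{\mathcal{N}}
\def\cT{\mathcal{T}}
\def\cY{\mathcal{Y}}
\def\cZ{\mathcal{Z}}
\def\la{\langle}
\def\ra{\rangle}
\newcommand{\wt}[1]{\widetilde{#1}}
\newcommand{\bs}[1]{\boldsymbol{#1}}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\err}{\mathsf{E}}

\title{Characterization of the one-bubble blow-up rates for the radial energy-critical wave equation in dimension 5}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{blow-up; critical nonlinearity; soliton}

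\begin{document}

\begin{abstract}
We study radial solutions of the equation
\[
\partial_{tt}u=\Delta u+|u|^{4/3}u
\]
in space dimension $5$ which blow up at $t=0$ by concentrating one ground state $W_{\lambda(t)}$, and we determine all the possible functions $\lambda$. Up to asymptotic equivalence, they are the functions $\lambda(t)=o(t)$ such that
\[
\int_0\frac{\lambda(t)^3}{t^4}\ud t<\infty\qquad\text{and}\qquad \frac{\lambda''}{\sqrt\lambda}\in H^{-1}.
\]
Nothing is assumed about the solution or its asymptotic profile beyond finite energy. In particular, $t^{1+\nu}$ is a blow-up rate for all $\nu>0$, $t|\log t|^{-\alpha}$ is one if and only if $\alpha>1/3$, and $t^{1+\nu}(2+\sin t^{-\alpha})$ is one if and only if $\alpha<\nu/4$.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{General setting}
This paper deals with real radial solutions of the focusing energy-critical wave equation in dimension $5$,
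\begin{equation}\label{eq:nlw}
\partial_{tt}u=\Delta u+f(u),\qquad f(u):=|u|^{4/3}u.\tag{NLW}
\end{equation}
Let $\cE$ be the space of radial pairs in $\dot H^1(\bR^5)\times L^2(\bR^5)$. A solution on an interval $I$ is a function $u\in L^{7/3}_{\rm loc}(I;L^{14/3})$ such that $\bs u:=(u,\partial_tu)\in C(I;\cE)$ and \eqref{eq:nlw} holds. The Cauchy problem is locally well-posed in this class, small solutions are global and remain small, and the speed of propagation is finite; see \cite{KM}. The \emph{ground states} are the stationary solutions
\[
W_\lambda(r):=\lambda^{-3/2}W(r/\lambda),\qquad W(r):=\Big(1+\frac{r^2}{15}\Big)^{-3/2}.
\]
We place the blow-up time at $t=0$ and work with $t>0$. Duyckaerts, Kenig and Merle described the blow-up near the ground states as follows.

\begin{theorem*}[\cite{DKM}]
Let $u$ be a radial solution on $(0,T]$ which blows up at $t=0$, and suppose that the distance from $\bs u(t)$ to $\{(W_\lambda,0):\lambda>0\}$ stays small enough. Then there are a continuous function $\lambda(t)=o(t)$ and a pair $\bs u^*\in\cE$ such that
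\begin{equation}\label{eq:bubble}
\lim_{t\to0^+}\|\bs u(t)-(W_{\lambda(t)},0)-\bs u^*\|_\cE=0.
\end{equation}
\end{theorem*}

The pair $\bs u^*$ is the \emph{asymptotic profile}. We say that a continuous positive function $\lambda(t)=o(t)$ is a \emph{blow-up rate} if \eqref{eq:bubble} holds for some radial solution and some $\bs u^*\in\cE$, of any size. This property is unchanged when $\lambda$ is multiplied by $1+o(1)$. The theorem above leaves open which functions are blow-up rates.

In dimension $3$, the rates $t^{1+\nu}$ were constructed by Krieger, Schlag and Tataru \cite{KST} for $\nu>1/2$ and by Krieger and Schlag \cite{KS} for $\nu>0$. Donninger, Huang, Krieger and Schlag \cite{DHKS} obtained slowly oscillating rates, and Kadar \cite{Ka} treated several bubbles. In dimension $4$, Hillairet and Rapha\"el \cite{HR} found smooth solutions with a rate close to the self-similar one.

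In dimension $5$, Jendrej \cite{J1} proved that every sufficiently regular radial profile which is positive at the origin is attained, with a rate comparable to $t^4$. He also constructed the rates $t^{1+\nu}$ for $\nu>8$. Samuelian \cite{Sa} extended this range to $\nu>3$, and obtained $\nu>1$ in dimension $4$. In the other direction, Jendrej \cite{J2} showed that in dimension $5$ one has $\lambda(t)\lesssim t^4$ if $\bs u^*\in H^{s+1}\times H^s$ with $s>3/2$, and raised the question of sharp bounds for less regular profiles.

\subsection{Main results}
We give a necessary and sufficient condition for a function to be a blow-up rate. A dot denotes the derivative $t\frac{\rm d}{{\rm d}t}$. Given $T>0$, we set $t_j:=2^{-j}T$ and $I_j:=[t_{j+1},t_j]$ for $j\ge0$.

\begin{mainthm}\label{thm:main}
Let $\lambda$ be a continuous positive function defined for small $t>0$, with $\lambda(t)=o(t)$. The following are equivalent.
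\begin{enumerate}
\item[(i)] $\lambda$ is a blow-up rate.
\item[(ii)] There are $T>0$ and a positive function $\ell\in C^2((0,T])$ such that $\ell/\lambda\to1$ as $t\to0^+$,
\[
\int_0^T\frac{\ell(t)^3}{t^4}\ud t<\infty,\qquad\text{and}\qquad \frac{\ell''}{\sqrt\ell}=G'\ \text{ for some }G\in L^2(0,T).
\]
\item[(iii)] There are $T>0$ and a positive function $m\in H^1_{\rm loc}((0,T])$ such that $tm^2/\lambda\to1$ as $t\to0^+$ and
\begin{equation}\label{eq:crit}
\int_0^T(m^6+\dot m^2)\frac{{\rm d}t}t+\sum_{j\ge0}\Big(\int_{I_j}\frac{\dot m^2}{m}\frac{{\rm d}t}t\Big)^2<\infty.
\end{equation}
\end{enumerate}
\end{mainthm}

The criterion is easy to apply to explicit functions.

\begin{mainthm}\label{thm:ex}
{\rm(a)} Suppose that $\lambda(t)=o(t)$ and that $(\lambda/t)^{1/4}$ is a nondecreasing Lipschitz function of $\log t$. Then $\lambda$ is a blow-up rate if and only if $\int_0\lambda^3t^{-4}\ud t<\infty$. In particular, $\ee^{-1/t}$ and $t^{1+\nu}$, for all $\nu>0$, are blow-up rates, and $t|\log t|^{-\alpha}$ is a blow-up rate if and only if $\alpha>1/3$.

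{\rm(b)} Let $\nu,\alpha>0$. Then $t^{1+\nu}(2+\sin t^{-\alpha})$ is a blow-up rate if and only if $\alpha<\nu/4$.
\end{mainthm}

Theorem~\ref{thm:main} thus replaces the ranges $\nu>8$ of \cite{J1} and $\nu>3$ of \cite{Sa} by the whole set of rates. Part (b) shows that this set is not determined by the size of $\lambda$: even a very small scale cannot oscillate freely.

The results concern radial solutions with one bubble. The solutions we construct are only claimed to lie in the energy space, and their profile is not prescribed. In these respects the theorems of \cite{J1,Sa} give additional information for the rates that they cover.

\subsection{Structure of the proof}
In Section~\ref{sec:formal} we explain the criterion at a formal level and prove that (ii) and (iii) are equivalent.

In Section~\ref{sec:linear} we write $u=W_\lambda+w$ and prepare two tools. One is the translation representation of Lax and Phillips \cite{LP}, which controls $w$ at the level of the energy. The other is a pointwise bound for $w$ far from the bubble. It comes from the classical Riemann function for the radial equation, with $r$ as the evolution variable.

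The error $w$ exerts a quadratic force on the scale. In Section~\ref{sec:force} we show that, at the linearized level, this force is attractive at every frequency. This rests on an inequality for the generalized eigenfunctions of the linearized operator, proved in Appendix~\ref{sec:sign}.

In Section~\ref{sec:error} we prove that (i) implies (iii). We first bound the flux of $w$. We then use the sign of the force to bound the oscillations of $\lambda$.

In Section~\ref{sec:constr} we prove that (iii) implies (i). We prescribe $w=0$ on the axis and solve the equation outwards in the light cone. Since we do not evolve in time, the unstable mode of $W$ plays no role. The iteration of \cite{KST,Sa} also uses zero data at $r=0$, for the ordinary differential equations which define the approximate solution. Here we treat the full equation in this way.

\subsection{Notation}
For radial functions we write $\la\varphi,\psi\ra:=\int_0^\infty\varphi\psi\,r^4\ud r$, and $\la\varphi,\psi\ra_R$ for the same integral over $(0,R)$. Norms in space refer to the measure $r^4\ud r$ unless stated otherwise. The $L^2$ norm of a function of time is $\|\cdot\|_2$, and $\cM$ is the centered maximal function on $\bR$; functions are extended by zero where necessary. If $K$ is an interval, $nK$ is the concentric interval of length $n|K|$. We set $\Box:=\partial_{tt}-\Delta$. Constants which depend on a parameter $R$ are denoted $C_R$, while $C$ and $\lesssim$ do not depend on $R$.

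Given a scale $\lambda(t)$, we always write
\[
\mu:=\sqrt\lambda,\qquad y:=\frac r\lambda,\qquad v:=\frac{\lambda''}{\mu},\qquad a:=\mu|\lambda''|+\frac{\lambda'^2}{\mu},\qquad \varphi^\lambda:=\lambda^{-3}\varphi(y).
\]
We use the radial bound $|w|\lesssim r^{-3/2}\|w\|_{\dot H^1}$ and the Strichartz estimate \cite{GV}
\begin{equation}\label{eq:str}
\|w\|_{L^{7/3}L^{14/3}}+\|\bs w\|_{L^\infty\cE}\lesssim\|\bs w(t_0)\|_\cE+\|\Box w\|_{L^1L^2}.
\end{equation}

\section{Formal picture and the condition on the rate}\label{sec:formal}
\subsection{Determination of the blow-up speeds}
It was found in \cite{J1} that a bubble placed in a slowly varying wave $u^*$ obeys, to leading order, the law $\lambda''={\rm const}\cdot u^*(t,0)\sqrt\lambda$. In dimension $5$, the values on the axis of the free waves of finite energy are exactly the derivatives of $L^2$ functions. This suggests the second condition in (ii). The first condition says that the tail $\lambda^{3/2}r^{-3}$ of the bubble has finite flux through the light cone.

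Observe that
\begin{equation}\label{eq:v}
v=2\mu''+2\frac{\mu'^2}{\mu}.
\end{equation}
The last term has a sign, so oscillations of the scale require a background with positive mean, which is costly in energy. However, the formal law ignores waves of length $\lesssim\lambda$. These add a quadratic force. If that force could be repulsive, it could take the place of the background, and there would be more rates. The main point in the proof of necessity is to exclude this.

\subsection{Equivalent forms of the condition}
The next lemma will be applied both to (ii) and to the modulation equations.

\begin{lemma}\label{lem:ode}
Let $\lambda\in C^1((0,T])$ be positive, with $\lambda=o(t)$. Suppose that there are $g\in L^2(0,T)$ and $b\in W^{1,1}_{\rm loc}$ such that
\begin{equation}\label{eq:ode1}
|\lambda'-b|\le\mu g,\qquad |b'|\le|\mu'|g+g^2,
\end{equation}
and that for every compact interval $I\subset(0,T)$, with $d(t):=\operatorname{dist}(t,\partial I)$,
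\begin{equation}\label{eq:ode2}
\int_Id^2\,\frac{\mu'^2}{\mu}\ud t\lesssim|I|\sup_I\mu+|I|^{3/2}\|g\|_{L^2(I)}.
\end{equation}
Then $m:=\sqrt{\lambda/t}$ satisfies \eqref{eq:crit} with the term $m^6$ omitted.
\end{lemma}

\begin{proof}
Let $z:=\mu'-\mu/(2t)=t^{-1/2}\dot m$, and set
\[
z_j:=\|z\|_{L^2(I_j)},\qquad z_j':=t_j^{1/2}\int_{I_j}\frac{z^2}\mu\ud t,\qquad \gamma_j:=\|g\|_{L^2(t_{j+3},t_{j-1})}.
\]
We have to show that $(z_j)$ and $(z_j')$ are in $\ell^2$. We claim that $(z_j)$ is bounded and that, for $j\ge2$,
\begin{equation}\label{eq:rec}
z_j\le\tfrac9{10}z_{j+1}+C\gamma_j,\qquad z_j'\lesssim z_j+\gamma_j.
\end{equation}
This suffices, because $(\gamma_j)\in\ell^2$.

By scaling, assume that $I_j=[2,4]$. Let $I=[\frac12,8]$, $\mu_*=\sup_I\mu$ and $\gamma=\gamma_j$. From \eqref{eq:ode2} we get $z_j'\lesssim\mu_*+\gamma$ and $z_j^2\lesssim\mu_*(\mu_*+\gamma)$. Hence $(z_j)$ is bounded. Moreover, \eqref{eq:rec} holds if $\gamma\ge\epsilon\mu_*$, where $\epsilon$ is a small constant.

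Suppose that $\gamma<\epsilon\mu_*$. By \eqref{eq:ode1} and \eqref{eq:ode2},
\[
\int_Id\,|b'|\ud t\lesssim\gamma\Big(\mu_*\int_Id^2\frac{\mu'^2}\mu\ud t\Big)^{1/2}+\gamma^2\lesssim\gamma\mu_*.
\]
Thus $\lambda'-b(2)$ is $O(\gamma\mu_*)$ in $L^1(I)$ and in $L^2(1,4)$. Let $\lambda_0$ be the affine function equal to $\lambda$ on $\partial I$. Then
\[
\|\lambda-\lambda_0\|_{L^\infty(I)}+\|\lambda'-\lambda_0'\|_{L^2(1,4)}\lesssim\gamma\mu_*\le\epsilon\mu_*^2.
\]
Since $\lambda_0>0$ on $I$, both $\lambda_0$ and $\lambda$ are comparable to $\mu_*^2$ on $[1,4]$. Hence $z_j'\lesssim z_j^2/\mu_*\lesssim z_j$. On $[1,4]$ we also have
\[
z=\frac{t\lambda'-\lambda}{2t\mu}=(1+O(\epsilon))\,\wt z+O_{L^2}(\gamma),\qquad \wt z:=-\frac{\lambda_0(0)}{2t\sqrt{\lambda_0}}.
\]
As $\lambda_0(8)>0$, we have $\lambda_0(2t)\ge\frac23\lambda_0(t)$ for $t\in[1,2]$. Therefore $\|\wt z\|^2_{L^2(2,4)}\le\frac34\|\wt z\|^2_{L^2(1,2)}$, and \eqref{eq:rec} follows for $\epsilon$ small.
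\end{proof}

For a function $B$ on $(0,T)$ we define
\[
\|B\|_\cY:=\Big(\sum_{j\ge0}t_j\Big(\int_{I_j}|B|\ud t\Big)^2\Big)^{1/2}.
\]
Young's inequality for sequences gives
\begin{equation}\label{eq:Y}
\Big\|\int_t^T|B|\ud t'\Big\|_2\lesssim\|B\|_\cY.
\end{equation}

\begin{lemma}\label{lem:reg}
Let $m$ satisfy \eqref{eq:crit}. There is a smooth function $\lambda=(1+o(1))tm^2$ such that
\[
\lambda/t+|\lambda'|+|\lambda\lambda''|\to0\quad\text{as }t\to0^+,\qquad v=g_1'+A_1,
\]
where $g_1$ and $A_1$ have the following property. For any $R$, set $\bar a(t):=\sup\{a(t'):|t'-t|\le R\lambda(t)\}$. Then, for $T$ small,
\[
\|g_1\|_2+\|\bar a\|_2+\big\||A_1|+(g_1^2+\bar a^2)/\mu\big\|_\cY<\infty.
\]
\end{lemma}

\begin{proof}
We work in the variable $\log t$. The first term of \eqref{eq:crit} implies that $m\to0$. Starting from $\log T$, divide the half-line into consecutive cells, the length of each being the value of $m^2$ at its right endpoint. The oscillation of $m$ on a cell is $\lesssim m\|\dot m\|_{L^2({\rm cell})}=o(m)$.

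On each cell, join the two endpoint values of $m$ by a rescaled copy of a fixed smooth monotone step, constant near its ends. Call the resulting function $\wt m$. Let $p$ be equal on each cell to the average of $|\dot m|$. Then
\[
\wt m/m\to1,\qquad |\dot{\wt m}|+\wt m^2|\ddot{\wt m}|\lesssim p,\qquad \wt mp\to0,
\]
and \eqref{eq:crit} holds with $p$ in place of $\dot m$, by Jensen's inequality. We drop the tilde and put $\lambda=tm^2$. We compute
\[
\lambda'=m^2+2m\dot m,\qquad t\lambda''=2(m\dot m+\dot m^2+m\ddot m),\qquad v=2t^{-3/2}(\ddot m+\dot m+\dot m^2/m).
\]
So $\lambda'$ and $\lambda\lambda''$ tend to $0$, and $\sqrt t\,a\lesssim m^3+p$. We take
\[
g_1:=2t^{-1/2}\dot m,\qquad A_1:=t^{-3/2}(3\dot m+2\dot m^2/m).
\]
For small $t$, the interval in the definition of $\bar a$ meets $O(R)$ cells, on which $m$ is almost constant. All the bounds now follow from \eqref{eq:crit} and from $\int_{I_j}m^5\frac{{\rm d}t}t\lesssim\big(\int_{I_j}m^6\frac{{\rm d}t}t\big)^{5/6}$.
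\end{proof}

\begin{proof}[Proof that {\rm(ii)} and {\rm(iii)} are equivalent]
Lemma~\ref{lem:reg} and \eqref{eq:Y} show that (iii) implies (ii). Assume (ii), and apply Lemma~\ref{lem:ode} to $\ell$, with $b=\ell'-\mu G$ and $g=|G|$. We have $b'=-\mu'G$, which gives \eqref{eq:ode1}. For $I=[t',t'']$, we obtain \eqref{eq:ode2} by integrating \eqref{eq:v} against $|I|^{-2}(t-t')^2(t''-t)^2$. Finally, $\int m^6\frac{{\rm d}t}t=\int\ell^3t^{-4}\ud t$.
\end{proof}

\section{Decomposition of the solution and linear estimates}\label{sec:linear}
\subsection{The equation for the error term}
Let $V:=f'(W)$, $L:=-\Delta-V$, $L_\lambda:=-\Delta-f'(W_\lambda)$ and $\Lambda W:=\frac32W+rW'$. With $c_0:=\frac32\,15^{3/2}$, we define
\[
\Theta:=-\Lambda W/c_0,\qquad Y:=3\Theta+r\Theta',\qquad U:=f''(W)\Lambda W=2V+rV',\qquad \kappa:=c_0\la\Theta,\Theta\ra.
\]
At infinity $\Theta=r^{-3}+O(r^{-5})$, and $|Y|+|rY'|\lesssim(1+r)^{-5}$. We have $L_\lambda\Theta^\lambda=0$. Differentiating this in $\lambda$ gives the first of the identities
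\begin{equation}\label{eq:LY}
LY=U\Theta,\qquad \la\Theta,Y\ra=\tfrac12\la\Theta,\Theta\ra;
\end{equation}
the second is an integration by parts. For a $C^2$ function $\lambda(t)$, put $q:=\frac23c_0\lambda^{3/2}$. Then
\begin{equation}\label{eq:dW}
\partial_t\Theta^\lambda=-\frac{\lambda'}\lambda Y^\lambda,\qquad
\partial_{tt}W_\lambda=q''\Theta^\lambda-\frac{q'\lambda'}\lambda Y^\lambda,\qquad
\la\partial_{tt}W_\lambda,\Theta^\lambda\ra=\kappa v.
\end{equation}
In particular, $|\partial_{tt}W_\lambda|\lesssim a(\lambda+r)^{-3}$. For $u=W_\lambda+w$, equation \eqref{eq:nlw} reads
\begin{equation}\label{eq:w}
\Box w=F:=f'(W_\lambda)w+N-\partial_{tt}W_\lambda,\qquad N:=f(W_\lambda+w)-f(W_\lambda)-f'(W_\lambda)w.
\end{equation}

We measure $w$ by the following functions of time, where $\omega:=r^{7/2}(\lambda+r)^{-3}$:
\[
w^\sharp:=\sup_rr|w|,\qquad w^\flat:=\int_0^\infty\frac{y^4|w|}{(1+y)^5}\ud r,\qquad B:=\frac{a^2}\mu+\int_0^\infty\omega w^2\ud r.
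\]
One checks directly that
\begin{equation}\label{eq:norms}
(w^\flat)^2\lesssim\mu\int_0^\infty\omega w^2\ud r\lesssim(w^\sharp)^2,\qquad \la|w|,|\partial_{tt}\Theta^\lambda|\ra\lesssim\frac{aw^\flat}\mu\lesssim B.
\end{equation}
As in Hedberg's inequality, we split the integral at the radius where the two available bounds for $|w|$ coincide, and find
\begin{equation}\label{eq:hed}
\|w\|_{L^{14/3}}^{7/3}\lesssim(w^\sharp)^2\big(\sup_rr^{3/2}|w|\big)^{1/3}.
\end{equation}
Since $|N|\lesssim W_\lambda^{1/3}w^2+|w|^{7/3}$, the bound $|w|\le r^{-3/2}$ implies
\begin{equation}\label{eq:N}
|N|\lesssim r^{-1/2}w^2,\qquad \la|N|,|\Theta^\lambda|\ra\lesssim B,\qquad \|N\|_{L^2}\lesssim(w^\sharp)^2.
\end{equation}

\subsection{Estimates along the characteristics}
The operator
\[
\cT\varphi(r):=r^2\varphi(r)-\int_r^\infty\rho\,\varphi(\rho)\ud\rho
\]
is unitary from $L^2(r^4{\rm d}r)$ to $L^2({\rm d}r)$, as one sees by the Mellin transform. To a pair $(w,\partial_tw)\in\cE$ we associate the function
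\[
\zeta(x):=\operatorname{sgn}(x)\,\phi(|x|)+\cT\partial_tw(|x|),\qquad \phi:=r^2\partial_rw+3rw,\qquad x\in\bR.
\]
This is a multiple of a unitary map from $\cE$ onto $L^2(\bR)$. Since $\cT\Delta w=\partial_r\phi$ and $\partial_r\cT\partial_tw=\partial_t\phi$, the equation $\Box w=F$ is equivalent to
\begin{equation}\label{eq:transport}
(\partial_t-\partial_x)\zeta=\cT F(t,|x|).
\end{equation}
We recover $w$ from $\partial_r(r^3w)=r\phi$. Thus, if $|\zeta(t,x)|\le H(t+x)$, then
\begin{equation}\label{eq:maj}
|w(t,r)|\le r^{-2}\int_{t-r}^{t+r}H,\qquad w^\sharp\lesssim\cM H,\qquad \sup_rr^{3/2}|w|\lesssim\|H\|_2.
\end{equation}
Moreover, for $\varphi=\Theta$ or $\varphi\in C_0^\infty$ we have $|\cT\varphi^\lambda|\lesssim\lambda^{-1}(1+y)^{-3}$, because $\cT r^{-3}=0$. By unitarity,
\begin{equation}\label{eq:wt}
|\la\partial_tw,\varphi^\lambda\ra|\lesssim\cM H.
\end{equation}
In the same way we get
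\begin{equation}\label{eq:TF}
|\cT\partial_{tt}W_\lambda|\lesssim\frac{a}{\lambda(1+y)^3},\qquad
|\cT(f'(W_\lambda)w)(r)|\lesssim\frac{\sup_{\rho\ge r}\rho|w(\rho)|}{\lambda(1+y)^3}.
\end{equation}

For a function $S(t,r)$ on $I\times(0,\infty)$, we denote by $[S](s):=\int_I|S(t,|s-t|)|\ud t$ its integral along the characteristic $t+x=s$.

\begin{lemma}\label{lem:char}
We have $\|[\cT F]\|_2\lesssim\|F\|_{L^1L^2}$. If $|S|\le h(t)\lambda^{-1}k(y)$ with $k$ nonincreasing, then $\|[S]\|_2\lesssim\|k\|_{L^1(0,\infty)}\|h\|_2$.
\end{lemma}

\begin{proof}
The first bound is Minkowski's inequality. For the second, if $\varphi\ge0$, then
$\int[S]\varphi\ud s\le2\|k\|_{L^1}\int h\,\cM\varphi\ud t$, and $\cM$ is bounded on $L^2$.
\end{proof}

\subsection{Estimates far from the bubble}
Fix $(t_0,r_0)$. Let $\tau:=t-t_0$, $J:=[t_0-r_0,t_0+r_0]$ and $\triangle:=\{0\le r\le r_0-|\tau|\}$. The oblique sides of $\triangle$ are $t=t_\pm(r):=t_0\pm(r_0-r)$. Set
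\[
\Gamma:=\frac{r_0^2+r^2-\tau^2}{4r_0^3},\qquad \Gamma_0:=\frac{r_0^2-\tau^2}{4r_0^3}.
\]
On $\triangle$ we have $\Gamma_0\le\Gamma\le2\Gamma_0\le(2r_0)^{-1}$, and on the oblique sides $\Gamma=r/(2r_0^2)$. For regular $w$ and $\varphi$, Green's formula and an integration by parts along the sides give
\begin{equation}\label{eq:green}
2r_0^4(\varphi w)(t_0,r_0)=\iint_\triangle(w\Box\varphi-\varphi\Box w)r^4\ud r\ud t+\sum_\pm\int_0^{r_0}w\Big(2r^4\frac{{\rm d}\varphi}{{\rm d}r}+4r^3\varphi\Big)\ud r.
\end{equation}
Here the last integrals, and the derivative ${\rm d}/{\rm d}r$, are taken along the sides. The function $\Gamma r^{-3}$ is the Riemann function: it solves the free equation and cancels the side terms. Its singularity produces a multiple of $w(t,0)$. So the solution of $\Box w=F$ which vanishes on the axis is
\begin{equation}\label{eq:side}
w(t_0,r_0)=-\iint_\triangle\Gamma\,rF\ud r\ud t.
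\end{equation}
Replacing $r^{-3}$ by $\Theta^\lambda$ removes the potential from this formula and leads to the following bounds.

\begin{lemma}\label{lem:far}
Let $R$ be large, $|\lambda'|\le1/R$ and $v=g_1'+A_1$. Let $w$ solve \eqref{eq:w}, either with finite energy or as a $C^2$ function on the triangles considered, and suppose that $|w|\le r^{-3/2}$.

{\rm(a)} If $r_0\ge R\lambda(t_0)$, then
\begin{equation}\label{eq:far}
\begin{aligned}
|w(t_0,r_0)|\lesssim{}&\int_J\Gamma_0(B+|A_1|)\ud t+r_0^{-2}\int_J\big(|g_1|+a+R^{-1}w^\flat\big)\ud t\\
&+r_0^{-2}\sum_\pm\int_0^{r_0}\big(\lambda\min(1,y)^4|w|\big)(t_\pm(r),r)\ud r.
\end{aligned}
\end{equation}

{\rm(b)} Let $K$ be an interval, $K_\rho$ its $\rho$-neighborhood, and $\wt B:=B+|A_1|+g_1^2/\mu$. If $\Omega\subset\{t\in K,\ R\lambda\le r\le\rho\}$ consists of points where {\rm(a)} applies, then
\begin{equation}\label{eq:tail}
\iint_\Omega\omega w^2\ud r\ud t\lesssim R^{-1/2}\int_{K_\rho}\wt B\ud t+\rho^{1/2}\Big(\int_{K_\rho}\wt B\ud t\Big)^2.
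\end{equation}
\end{lemma}

\begin{proof}
(a) Note that $\lambda\le2r_0/R$ on $J$. We use \eqref{eq:green} with $\varphi=\Gamma\Theta^\lambda$; it extends to finite energy solutions by mollification. The left side is $r_0^3\Theta^\lambda w(t_0,r_0)$, and $r_0^3\Theta^\lambda\ge\frac12$ at this point. The double integral equals
\[
\iint_\triangle\Big(w\,(\Box-f'(W_\lambda))\varphi-\varphi N+\varphi\,\partial_{tt}W_\lambda\Big)r^4\ud r\ud t.
\]
Using $\Box\Gamma=-3r_0^{-3}$, we find
\[
(\Box-f'(W_\lambda))\varphi=r_0^{-3}\Big(\frac{\tau\lambda'}\lambda-1\Big)Y^\lambda+\Gamma\,\partial_{tt}\Theta^\lambda.
\]
The term with $Y^\lambda$ contributes $\lesssim r_0^{-2}\int_J(|\lambda'|+\lambda/r_0)w^\flat\ud t$. The terms with $\partial_{tt}\Theta^\lambda$ and $N$ contribute $\lesssim\int_J\Gamma_0B\ud t$, by \eqref{eq:norms} and \eqref{eq:N}. Since $|\Theta^\lambda\partial_{tt}W_\lambda|r^4\lesssim ar^{-2}$, formula \eqref{eq:dW} gives
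\[
\int_0^{r_0-|\tau|}\varphi\,\partial_{tt}W_\lambda\,r^4\ud r=\kappa\Gamma_0v+O(ar_0^{-2}).
\]
We integrate $\Gamma_0g_1'$ by parts, using $|\partial_t\Gamma_0|\le r_0^{-2}$. Finally, on the sides,
\[
2r^4\frac{{\rm d}\varphi}{{\rm d}r}+4r^3\varphi=r_0^{-2}r^4Y^\lambda(1\pm y\lambda')=O\big(r_0^{-2}\lambda\min(1,y)^4\big).
\]

(b) We square \eqref{eq:far}, multiply by $r_0^{1/2}\ge\omega$ and integrate in $(t_0,r_0)$. Only times $t$ with $R\lambda(t)\le2r_0$ occur. The first term is at most $r_0^{-1}\int_J\wt B$, and contributes
\[
\lesssim\Big(\int_{K_\rho}\wt B\Big)^2\int_0^\rho r_0^{-1/2}\ud r_0.
\]
Let $h:=|g_1|+a+w^\flat$, so that $h^2\lesssim\mu\wt B$. The square of the second term is $\lesssim r_0^{-3}\int_Jh^2$, and contributes
\[
\lesssim\int_{K_\rho}h(t)^2\int_{R\lambda(t)/2}^\infty r_0^{-3/2}\ud r_0\ud t\lesssim R^{-1/2}\int_{K_\rho}\wt B.
\]
For the third term we use the Cauchy--Schwarz inequality in $r$ and change the variable $t_0$ to $t_\pm(r)$. This gives the bound
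\[
\int_{K_\rho}\int_0^\infty\lambda^2\min(1,y)^8w^2\int_{R\lambda/2}^\infty r_0^{-5/2}\ud r_0\ud r\ud t\lesssim R^{-3/2}\int_{K_\rho}B,
\]
because $\mu\min(1,y)^8\lesssim\omega$.
\end{proof}

\section{The force exerted on the bubble}\label{sec:force}
In this section $\lambda=1$, functions are complex-valued, and $k\ne0$ is a real time frequency. We fix a real radial $\cZ\in C_0^\infty$ with $\la\Lambda W,\cZ\ra\ne0$, on which the constants may depend. For $\beta\in\mathbb C$, which stands for $\lambda'$, we define
\begin{gather*}
\|w\|_R^2:=\int_0^R\omega|w|^2\ud r,\qquad \cN^2:=|\beta|^2+|k\beta|^2+\|w\|_R^2,\\
\cF_R:=\frac\kappa2|\beta|^2-\operatorname{Re}\big(ik\beta\la\bar w,Y\ra_R\big)+\frac1{2c_0}\la Uw,\bar w\ra_R.
\end{gather*}
The quadratic form $\cF_R$ is bounded with respect to $\cN$, uniformly in $R$ and $k$.

\begin{proposition}\label{prop:force}
There is $c>0$ such that, for all large $R$ and all $k\neq0$, the following holds. Let $w\in H^1(\{r<R\})$ be radial and satisfy
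\begin{equation}\label{eq:frozen}
(L-k^2)w-ik\beta\Lambda W=F_0+kF_1
\end{equation}
in this ball. Then $c\,\cN^2\le\cF_R+C_R\err^2$, where
\[
\err:=\|r^2F_0\|_R+\|F_1\|_R+|\la w,\cZ\ra|+\big|ik\beta\la\Lambda W,\cZ\ra-\la w,L\cZ\ra\big|.
\]
\end{proposition}

\begin{proof}
By conjugation we may assume that $k>0$. Put $F=F_0+kF_1$ and $e:=w+ik^{-1}\beta\Lambda W$, so that $(L-k^2)e=F$. We will use Hardy's inequality in the form
\begin{equation}\label{eq:hardy}
\Big\|r^{7/4}\int\max(r,\rho)^{-3}|F(\rho)|\rho^4\ud\rho\Big\|_{L^2({\rm d}r)}\lesssim\|r^{15/4}F\|_{L^2({\rm d}r)}.
\end{equation}

\emph{Step 1: high frequencies.} Let $k\ge k_0$, with $k_0$ large. The function $\psi:=r^2e$ solves
\[
-\psi''-k^2\psi=(V-2r^{-2})\psi+r^2F.
\]
Let $\psi_0=\alpha_+\ee^{ikr}+\alpha_-\ee^{-ikr}$ have the same Cauchy data as $\psi$ at $r=R$, and put $\alpha^2=|\alpha_+|^2+|\alpha_-|^2$. By Duhamel's formula and Gronwall's lemma, for $1/k\le r\le R$,
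\[
|\psi-\psi_0|\lesssim\frac{\alpha}{kr}+\frac1k\int_r^R\rho^2|F|\ud\rho\le\frac\alpha{kr}+\int_r^R\big(\rho^3|F_0|+\rho^2|F_1|\big)\ud\rho.
\]
By Hardy's inequality, the part of $\|e-r^{-2}\psi_0\|_R$ coming from $r\ge1/k$ is at most $Ck^{-1/4}\alpha+C_R\err$. We also get $|\psi(1/k)|\le C\alpha+C_Rk^{1/4}\err$.

In the ball $r<1/k$ we have $k^2+V\le2k^2$, which is below the first Dirichlet eigenvalue. The radial Dirichlet Green function of $L-k^2$ in this ball is therefore $O(\max(r,\rho)^{-3})$. By \eqref{eq:hardy},
\[
\|e\|_{1/k}\lesssim k^{-1/4}|\psi(1/k)|+\err.
\]
Next, $|k\beta|\lesssim\|w\|_R+\err$ by the last term of $\err$, and $\|w-e\|_R\lesssim k^{-2}|k\beta|$. Altogether, for $k_0$ large,
\[
\cN\le C\alpha+C_R\err,\qquad |\beta|+\|w-r^{-2}\psi_0\|_R\le Ck^{-1/4}\alpha+C_R\err.
\]
Integrating by parts, we find, uniformly in $R$,
\[
\la r^{-2}\psi_0,Y\ra_R=O(\alpha/k),\qquad \int_0^RU|\psi_0|^2\ud r=\alpha^2\int_0^RU\ud r+O(\alpha^2/k).
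\]
Since $\int_0^RU\ud r=RV(R)+\int_0^RV\ud r\ge\int_0^1V\ud r$, we obtain
\[
\cF_R\ge(c_1-Ck^{-1/4})\alpha^2-C_R\err(\alpha+\err)
\]
for some $c_1>0$. This proves the result for $k\ge k_0$, with $k_0$ independent of $R$.

\emph{Step 2: reduction to the homogeneous equation.} Let $k\le k_0$. The operator $L-k^2$ has a radial Green function on $\{r<R\}$ bounded by $C_R\max(r,\rho)^{-3}$. By \eqref{eq:hardy}, we can remove $F$ by changing $w$ by at most $C_R\err$ in norm. We can then achieve $\la w,\cZ\ra=0$ by adding $\sigma'(\Lambda W,ik)$ to $(w,\beta)$, with $|\sigma'|\le C_R\err$; this preserves \eqref{eq:frozen}. It is thus enough to prove that $\cF_R\gtrsim\cN^2$ when $F=0$ and $\la w,\cZ\ra=0$.

Let $e_k$ be the regular radial solution of $Le_k=k^2e_k$ with $e_k(0)=\Lambda W(0)$. Up to a complex factor,
\[
w=e_k-z\Lambda W,\qquad \beta=-ikz,\qquad z:=\frac{\la e_k,\cZ\ra}{\la\Lambda W,\cZ\ra}.
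\]
Applying \eqref{eq:side} to $\ee^{ikt}(e_k-\Lambda W)$, we get
\[
|e_k-\Lambda W|(r)\le\int_0^r\rho\big(V|e_k-\Lambda W|+k^2|\Lambda W|\big)\ud\rho.
\]
Hence $|e_k-\Lambda W|\lesssim k^2$ for all $r$, and $z=1+O(k^2)$. For $r$ comparable to $1/k$, the equation then shows that $\psi=r^2e_k$ satisfies $|\psi|+|\psi'|/k\lesssim1$. By Gronwall's lemma this bound persists for all $r\ge1/k$. Therefore
\begin{equation}\label{eq:lowk}
|w|\lesssim\min(k^2,r^{-2}),\qquad \|w\|_\infty^2=\int_0^\infty\omega|w|^2\ud r\lesssim k^{5/2}.
\end{equation}

\emph{Step 3: low and intermediate frequencies.} For small $k$ we have $|\beta|\sim k$. By \eqref{eq:lowk}, $\cF_R=\frac\kappa2|\beta|^2+O(k^{5/2})\gtrsim\cN^2$, uniformly in $R$.

There remains a compact interval $k\in[k_1,k_0]$ with $k_1>0$. On it $\cN\lesssim1$, and $\cF_R\to\cF_\infty$ uniformly as $R\to\infty$, by \eqref{eq:lowk}. From \eqref{eq:LY},
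\[
\la U\Lambda W,e_k\ra=-c_0k^2\la Y,e_k\ra,\qquad \la U\Lambda W,\Lambda W\ra=0,\qquad \la\Lambda W,Y\ra=-\kappa/2.
\]
Consequently
\[
\cF_\infty=\frac\kappa2k^2z^2-k^2z\Big(\la e_k,Y\ra+\frac\kappa2z\Big)+\frac{\la Ue_k,e_k\ra}{2c_0}+k^2z\la e_k,Y\ra=\frac{\la Ue_k,e_k\ra}{2c_0}.
\]
This is continuous in $k$, and it is positive by Proposition~\ref{prop:sign}. So it is bounded below on $[k_1,k_0]$.
\end{proof}

\section{Evolution of the error term}\label{sec:error}
Fix a nonzero function $\cZ_0\ge0$ in $C_0^\infty((1,2))$, and let $\cZ(r):=\cZ_0(r/R_0)$ with $R_0$ large. Let $u$ be a solution which stays close to the ground states on a compact interval $I$. By the implicit function theorem, there is a function $\lambda\in C^2(I)$ such that $w=u-W_\lambda$ satisfies $\la w,\cZ^\lambda\ra=0$. Differentiating this condition twice, we get
\begin{equation}\label{eq:mod}
\la\partial_{tt}W_\lambda,\cZ^\lambda\ra+\la w,L_\lambda\cZ^\lambda\ra=\la N,\cZ^\lambda\ra+2\la\partial_tw,\partial_t\cZ^\lambda\ra+\la w,\partial_{tt}\cZ^\lambda\ra.
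\end{equation}
The once differentiated condition and \eqref{eq:mod} bound $|\lambda'|$ and $|\lambda\lambda''|$ by the distance to the ground states. We may therefore assume that
\begin{equation}\label{eq:eta}
\|\bs w\|_\cE+\sup_rr^{3/2}|w|+|\lambda'|+|\lambda\lambda''|\le\eta\quad\text{on }I.
\end{equation}
We will choose $R_0$ first, then a radius $R$, and finally $\eta$. No constant depends on $I$.

\subsection{Bound on the flux}
\begin{proposition}\label{prop:flux}
If $R_0$ is large and $\eta$ is small, then $H(s):=\sup_{t\in I}|\zeta(t,s-t)|$ satisfies
\[
\|H\|_2+\|a\|_{L^2(I)}\le C(R_0)\,\eta.
\]
\end{proposition}

\begin{proof}
Let $I=[t',t'']$. For $0\le z\le R_0$, let $H_z(s)$ be the supremum restricted to the times such that $|s-t|\ge z\lambda(t)$, and let $h(z):=\|H_z\|_2$. This is finite by \eqref{eq:transport} and Lemma~\ref{lem:char}, since $F\in L^1(I;L^2)$. We write $D$ for any quantity bounded by $C(R_0)(\eta+\eta h(0)+h(0)^2)$.

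We follow each characteristic away from the axis, that is, backward in time if $x>0$ and forward if $x<0$. It stays in the region $y\ge z$, because $R_0|\lambda'|<1$. Hence
\[
H_z(s)\le|\zeta(t',s-t')|+|\zeta(t'',s-t'')|+[\mathbf 1_{y\ge z}\cT F](s).
\]
By \eqref{eq:N}, \eqref{eq:maj} and Lemma~\ref{lem:char}, it follows that
\begin{equation}\label{eq:hz}
h(z)\le D+\big\|[\mathbf 1_{y\ge z}\cT(f'(W_\lambda)w-\partial_{tt}W_\lambda)]\big\|_2.
\end{equation}
By orthogonality, $w(t)$ vanishes at some $r_1\in(R_0\lambda,2R_0\lambda)$. Then $r^3w=\int_{r_1}^r\rho\phi\ud\rho$, which gives
\begin{equation}\label{eq:poinc}
r|w(t,r)|\lesssim(R_0/z)^2\,\cM H_z(t)\qquad\text{for }y\ge z,\ 0<z\le R_0.
\end{equation}

\emph{Step 1: the scale.} We multiply \eqref{eq:mod} by $\lambda$ and use \eqref{eq:dW}. We have $\la\Theta,\cZ\ra\sim R_0^2$, $|\la Y,\cZ\ra|\lesssim1$ and $|L\cZ|\lesssim R_0^{-2}$. The left side is handled by \eqref{eq:poinc}, and the right side by \eqref{eq:N}, \eqref{eq:maj} and \eqref{eq:wt}. We obtain
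\[
|q''|\le C\cM H_{R_0}+CR_0^{-2}\frac{\lambda'^2}\mu+C(R_0)\,\eta\,\cM H.
\]
On the other hand, integrating the identity
\[
(\lambda'^3)'=\frac3{c_0}\,\frac{\lambda'^2}\mu\,q''-\frac32\,\frac{\lambda'^4}\lambda
\]
yields $\|\lambda'^2/\mu\|_2\lesssim\|q''\|_2+\eta^{3/2}$. Since $a\lesssim|q''|+\lambda'^2/\mu$, we conclude for $R_0$ large that
\[
\|a\|_2\le Ch(R_0)+D.
\]

\emph{Step 2: the region $y\ge R_0$.} We combine \eqref{eq:hz}, \eqref{eq:TF}, \eqref{eq:poinc} and Lemma~\ref{lem:char}, with $k(y)=\max(y,R_0)^{-3}$. This gives $h(R_0)\le D+CR_0^{-2}h(R_0)$. We fix $R_0$ so that the last term is absorbed. Then $h(R_0)+\|a\|_2\le D$, and the whole contribution of $\partial_{tt}W_\lambda$ to \eqref{eq:hz} is at most $D$.

\emph{Step 3: the region $y\le R_0$.} Let $z_0>0$. For $z_0\le y\le R_0$ we have
\[
|\cT(f'(W_\lambda)w)|\le C(z_0)\lambda^{-1}\cM H_y(t).
\]
In this region we parametrize each half of a characteristic by $y$, so that $|{\rm d}t|\sim\lambda|{\rm d}y|$. For fixed $y$, the maps $t\mapsto t\pm y\lambda(t)$ are uniformly bi-Lipschitz. Minkowski's inequality gives
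\[
h(z)\le D+C(z_0)\int_z^{R_0}h(y)\ud y\qquad(z_0\le z\le R_0).
\]
By Gronwall's lemma, $h(z_0)\le C(z_0)D$. For $y\le z_0$ we use \eqref{eq:TF}, $w^\sharp\lesssim\cM H$ and $k=\mathbf 1_{[0,z_0]}$. We get $h(0)\le C(z_0)D+Cz_0h(0)$, and we fix $z_0$ small. Thus
\[
h(0)\lesssim\eta+\eta h(0)+h(0)^2.
\]
The quantity $h(0)$ depends continuously on $t''$, and is $\lesssim\eta$ when $t''=t'$. Hence $h(0)\lesssim\eta$, and then $\|a\|_2\lesssim\eta$.
\end{proof}

From now on $R_0$ is an absolute constant.

\subsection{Bound on the oscillations of the scale}
Define
\[
P:=\la\partial_tw,\Theta^\lambda\ra-\la w,\partial_t\Theta^\lambda\ra,\qquad Q:=\la w,\partial_{tt}\Theta^\lambda\ra-\la N,\Theta^\lambda\ra.
\]
Pairing \eqref{eq:w} with $\Theta^\lambda$, we find $\kappa v+P'=-Q$. By \eqref{eq:v}, this can be written as
\begin{equation}\label{eq:mom}
(2\kappa\mu'+P)'=-\Phi,\qquad \Phi:=2\kappa\frac{\mu'^2}\mu+Q.
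\end{equation}
By \eqref{eq:norms}, \eqref{eq:N}, \eqref{eq:maj} and \eqref{eq:wt},
\begin{equation}\label{eq:PQ}
|P|\lesssim\cM H,\qquad \mu|Q|\lesssim\mu B\lesssim a^2+(\cM H)^2.
\end{equation}
We now show that, on average in time, $\Phi$ dominates the quantity
\[
A:=B+\lambda'^2\lambda^{-3/2}.
\]

\begin{proposition}\label{prop:osc}
If $\eta$ is small, then for all intervals $I'\subset I$ and $K$ with $5K\subset I'$,
\[
|K|\int_KA\ud t\lesssim\sup_{I'}\mu+|I'|^{1/2}\|\cM H\|_{L^2(I')}.
\]
\end{proposition}

\begin{proof}
Call $K$ \emph{short} if $\sup_{3K}\lambda\ge\eta^{1/2}|K|$. In this case $\lambda$ is almost constant on $3K$. Since $A\lesssim\eta^2\lambda^{-3/2}$, we get
\begin{equation}\label{eq:short}
|K|^{1/2}\int_KA\lesssim\eta,\qquad |K|\int_KA\lesssim\sup_K\mu.
\end{equation}
In the first two steps, $K$ is not short and $5K\subset I'$.

\emph{Step 1: near the bubble.} Let $\chi$ be a cut-off equal to $1$ on $K$ and supported in $2K$. Let $A_R$ be defined like $A$, with the integral in $r$ restricted to $r\le R\lambda$. We claim that
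\begin{equation}\label{eq:inner}
c\int\chi^2A_R\ud t\le\int\chi^2\Phi\ud t+\big(CR^{-1/2}+C_R\eta^{1/3}\big)\int_{2K}A\ud t,
\end{equation}
with $c>0$ independent of $R$.

Choose $\chi_0\in C_0^\infty((-1,1))$ with $\int\chi_0^2=1$, and let $\vartheta(t)$ be a primitive of $1/\lambda$. For $\sigma\in\bR$, put
\[
\chi_\sigma(t):=\chi(t)\,\chi_0\big(\eta^{1/2}\vartheta(t)-\sigma\big).
\]
Then $\int\chi_\sigma^2\ud\sigma=\chi^2$, and each time lies in the support of $\chi_\sigma$ for a set of $\sigma$ of measure at most $2$. So it suffices to prove \eqref{eq:inner} with $\chi_\sigma$ in place of $\chi$ and with the last integral taken over $\operatorname{supp}\chi_\sigma$. By scaling, we may assume that $\lambda=1$ at one point of this support. On the whole support we then have
\[
|\lambda-1|+|\chi_\sigma'|+|\chi_\sigma''|\lesssim\eta^{1/2}.
\]

Let $\wt w:=\chi_\sigma w$ and $\beta:=\chi_\sigma\lambda'$. By \eqref{eq:w},
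\[
\partial_{tt}\wt w+L\wt w-\beta'\Lambda W=F_0+\partial_tF_1,\qquad F_1:=2\chi_\sigma'w.
\]
Since $|N|\lesssim\eta r^{-2}|w|$, we have, for $r\le2R$,
\[
|F_0|\le C_R\,\eta^{1/2}\big(r^{-2}|w|+|\lambda'|+|\lambda''|\big)\quad\text{on }\operatorname{supp}\chi_\sigma,
\]
and $F_0=0$ elsewhere. By orthogonality, $\la\wt w,\cZ\ra=O(\eta^{1/2}A^{1/2})$. In \eqref{eq:mod} we bound the term with $\partial_tw$ by $C\eta|\lambda'|$, and obtain
\[
\beta'\la\Lambda W,\cZ\ra-\la\wt w,L\cZ\ra=O(\eta^{1/2}A^{1/2}).
\]
We take the Fourier transform in time, apply Proposition~\ref{prop:force} with the radius $2R$, and use Plancherel's theorem. This gives
\[
c\int\chi_\sigma^2A_R\ud t\le\int\chi_\sigma^2\Phi_R\ud t+C_R\,\eta^{1/2}\int_{\operatorname{supp}\chi_\sigma}A\ud t,
\]
where
\[
\Phi_R:=\frac\kappa2\lambda'^2-\lambda''\la w,Y\ra_{2R}+\frac1{2c_0}\la Uw,w\ra_{2R}.
\]
It remains to compare $\Phi_R$ with $\Phi$. We have
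\[
|N-\tfrac12f''(W_\lambda)w^2|\lesssim|w|^{7/3}\le\eta^{1/3}r^{-1/2}w^2,\qquad
\partial_{tt}\Theta^\lambda=-\frac{\lambda''}\lambda Y^\lambda+O\big(\lambda'^2(1+r)^{-5}\big).
\]
For $r\ge2R$ we have $|U|r^4\lesssim R^{-1/2}\omega$, and $\int_{2R}^\infty|wY|r^4\ud r\lesssim R^{-3/4}A^{1/2}$. Therefore $|\Phi-\Phi_R|\le(CR^{-1/2}+C_R\eta^{1/3})A$, and \eqref{eq:inner} follows.

\emph{Step 2: the whole space.} By \eqref{eq:mom} and \eqref{eq:PQ},
\[
\int\chi^2\Phi\ud t=\int\big((\chi^2)'P-2\kappa(\chi^2)''\mu\big)\ud t\lesssim|K|^{-1}\sup_{2K}\mu+|K|^{-1/2}\|\cM H\|_{L^2(2K)}.
\]
For $R\lambda\le r\le|K|$ we use \eqref{eq:tail}, with $g_1=2\mu'$ and $A_1=2\mu'^2/\mu$, so that $\wt B\lesssim A$. For $r\ge|K|$ we use $\int_{|K|}^\infty\omega w^2\ud r\lesssim|K|^{-1/2}(\cM H)^2$. Adding these bounds to \eqref{eq:inner}, we get
\begin{equation}\label{eq:iter}
\begin{aligned}
\int_KA\le{}&\theta\int_{3K}A+C|K|^{1/2}\Big(\int_{3K}A\Big)^2\\
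&+C|K|^{-1}\sup_{3K}\mu+C|K|^{-1/2}\|\cM H\|_{L^2(3K)},
\end{aligned}
\end{equation}
where $\theta=CR^{-1/2}+C_R\eta^{1/3}$. We fix $R$, and then take $\eta$ small, so that $\theta\le1/100$.

\emph{Step 3: iteration.} We use a standard absorption argument, as in \cite{Si}. The interval $3K$ is the union of six intervals $K'$ of length $|K|/2$, and each of them satisfies $5K'\subset5K$. Write $\mathcal A(K):=|K|^{1/2}\int_KA$. If $K$ is not short, then \eqref{eq:iter} and Proposition~\ref{prop:flux} give
\[
\mathcal A(K)\le\tfrac12\max_{K'}\mathcal A(K')+C\max_{K'}\mathcal A(K')^2+C\eta^{1/4}.
\]
All sufficiently small intervals are short. By \eqref{eq:short} and induction on the length, $\mathcal A(K)\lesssim\eta^{1/4}$ whenever $5K\subset I'$.

We can now bound the quadratic term in \eqref{eq:iter} by $C\eta^{1/4}\int_{3K}A$. Let $X$ be the supremum of $|K|\int_KA$ over all $K$ with $5K\subset I'$; it is finite. From \eqref{eq:short} and \eqref{eq:iter},
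\[
X\le12(\theta+C\eta^{1/4})X+C\sup_{I'}\mu+C|I'|^{1/2}\|\cM H\|_{L^2(I')}.
\]
The first term on the right is absorbed, which finishes the proof.
\end{proof}

\begin{proof}[Proof that {\rm(i)} implies {\rm(iii)}]
Let $u$ satisfy \eqref{eq:bubble}. We first reduce to a small profile. Choose $\rho$ so that $\bs u^*$ is small on $\{r<4\rho\}$, and then $T\ll\rho$. Multiply $\bs u(T)$ by a cut-off equal to $1$ for $r\le\rho$ and to $0$ for $r\ge2\rho$. By finite speed of propagation, the new solution exists on $(0,T]$. It equals $u$ for $r<\rho-T$, and it equals a small solution for $r>\rho/4+T$. So it stays as close as we wish to $(W_{\lambda(t)},0)$.

The orthogonality condition now defines a $C^2$ scale on $(0,T]$ for which \eqref{eq:eta} holds. Its ratio to the original scale tends to $1$, because $\mu^{-1}\la u-W_\lambda,\cZ^\lambda\ra\to0$ for the original scale, by \eqref{eq:bubble}. We denote the new scale by $\lambda$.

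We apply Proposition~\ref{prop:flux} on $[t',T]$ and let $t'\to0$. We obtain $g:=C(\cM H+a)\in L^2(0,T)$. Put $b:=\lambda'+\mu P/\kappa$. Then $\kappa b'=\mu'P-\mu Q$, so \eqref{eq:ode1} follows from \eqref{eq:PQ}. Summing the bound of Proposition~\ref{prop:osc} over a Whitney decomposition of $I'$ gives \eqref{eq:ode2}. Thus Lemma~\ref{lem:ode} applies. Finally, by Hardy's inequality for the function $\lambda^{3/4}$,
\[
\int_0^Tm^6\frac{{\rm d}t}t=\int_0^T\frac{\lambda^3}{t^4}\ud t\lesssim\int_0^T\frac{\lambda'^4}\lambda\ud t\le\|a\|_2^2<\infty.\qedhere
\]
\end{proof}

\section{Construction of the solution and conclusion}\label{sec:constr}
Assume (iii), and let $\lambda$, $g_1$, $A_1$, $\bar a$ be given by Lemma~\ref{lem:reg}. It suffices to show that this function $\lambda$ is a blow-up rate. Let $R$ be a large constant. Once $R$ is fixed, the quantity
\[
\delta:=\sup_{(0,2T)}\big(\lambda/t+|\lambda'|+|\lambda\lambda''|\big)+\|g_1\|_2+\|\bar a\|_2+\big\||A_1|+(g_1^2+\bar a^2)/\mu\big\|_\cY
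\]
tends to $0$ with $T$; the norms are taken on $(0,T)$. Let $\mathcal D:=\{0\le r<\min(t,T-t)\}$.

\subsection{The solution in the light cone}
\begin{proposition}\label{prop:cone}
For $R$ large and $T$ small, equation \eqref{eq:w} has a $C^2$ solution $w$ in $\mathcal D$ with $w(t,0)=0$. After extension by zero outside $\mathcal D$, it satisfies
\begin{gather}
X:=\sup r^{3/2}|w|+\|w^\sharp\|_2+\|B\|_\cY\le C_R\delta,\label{eq:X}\\
|w|\le C_R\,\bar a/\lambda\le\lambda^{-3/2}\qquad\text{for }y\le R.\label{eq:near}
\end{gather}
\end{proposition}

\begin{proof}
We solve \eqref{eq:side}, with $F$ as in \eqref{eq:w}, on the compact sets
\[
\mathcal D_{\epsilon,\rho}:=\{0\le r\le\min(t-\epsilon,\,T-\epsilon-t,\,\rho)\}.
\]
Each of them contains the triangles of its points. The equation is of Volterra type in $r$, since
\begin{equation}\label{eq:volt}
|w(t_0,r_0)|\le\int_0^{r_0}r\sup_{|\tau|\le r_0-r}|F(t,r)|\ud r.
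\end{equation}
Picard iteration gives a unique solution for small $\rho$. It is $C^2$ because $f\in C^2$, and it can be continued in $\rho$ as long as it stays bounded. It is therefore enough to prove \eqref{eq:X} and \eqref{eq:near} for the restriction of $w$ to $\mathcal D_{\epsilon,\rho}$, uniformly in $\epsilon$ and $\rho$.

If $r_0\le R\lambda(t_0)$, then $\lambda$ is comparable to $\lambda_0:=\lambda(t_0)$ on $\triangle$. As long as $|w|\le\lambda_0^{-3/2}$, we have $|F|\lesssim\lambda_0^{-2}|w|+\lambda_0^{-3}\bar a(t_0)$ there. Since $\mu\bar a\lesssim\delta$, the bound \eqref{eq:near} follows from \eqref{eq:volt} and Gronwall's lemma.

The quantity $X$ is continuous in $\rho$, and $X\le\delta$ for $\rho=0$. Suppose that $X\le1$, so that Lemma~\ref{lem:far} applies, and let $r_0\ge R\lambda(t_0)$. Since $\Gamma_0\le r_0^{-2}(t-t_0+r_0)$, Fubini's theorem gives
\[
\int_J\Gamma_0(B+|A_1|)\ud t\le r_0^{-2}\int_J\int_t^T(B+|A_1|)\ud t'\ud t.
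\]
By \eqref{eq:near}, $\lambda\min(1,y)^4|w|\le C_R\bar a+R^{-1}w^\sharp$. So \eqref{eq:far} becomes
\[
|w(t_0,r_0)|\le r_0^{-2}\int_JH_0\ud t,\qquad H_0:=C\Big(|g_1|+C_R\bar a+R^{-1}w^\sharp+\int_t^T(B+|A_1|)\ud t'\Big).
\]
Together with \eqref{eq:Y} and \eqref{eq:near}, this yields
\begin{equation}\label{eq:X1}
\sup r^{3/2}|w|+\|w^\sharp\|_2\le C_R\delta+C\|B\|_\cY+CR^{-1}X.
\end{equation}

To estimate $\int_{I_j}B$, we use \eqref{eq:near} for $r\le R\lambda$, \eqref{eq:tail} for $R\lambda\le r\le t_j/4$, and $|w|\le w^\sharp/r$ for $r\ge t_j/4$. Put $b_j:=t_j^{1/2}\int_{I_{j-1}\cup I_j\cup I_{j+1}}\wt B$, with $I_{-1}=\emptyset$. We get
\[
t_j^{1/2}\int_{I_j}B\le C_R\,t_j^{1/2}\int_{I_j}\frac{\bar a^2}\mu+CR^{-1/2}b_j+Cb_j^2+C\|w^\sharp\|_{L^2(I_j)}^2.
\]
Since $\|(b_j)\|_{\ell^2}\lesssim X+\delta$, it follows that $\|B\|_\cY\le C_R\delta+CR^{-1/2}X+CX^2$. With \eqref{eq:X1} we obtain
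\[
X\le C_R\delta+CR^{-1/2}X+CX^2.
\]
We fix $R$ large and then $T$ small. A continuity argument proves \eqref{eq:X}.
\end{proof}

From now on $R$ is an absolute constant.

\subsection{Finiteness of the energy}
With $w$ extended by zero outside $\mathcal D$, we define on $(0,T)\times(0,\infty)$
\[
\wt F:=f'(W_\lambda)w+N-\partial_{tt}W_\lambda,\qquad \mathfrak f(t):=\int_0^\infty r\wt F(t,r)\ud r.
\]
By \eqref{eq:N}, \eqref{eq:TF}, \eqref{eq:X} and Lemma~\ref{lem:char}, we have $[\cT\wt F]\in L^2(\bR)$. Let $T_1:=T/4$.

\begin{lemma}\label{lem:trace}
There is $\zeta_0\in L^2(0,T_1)$ such that $\zeta_0'=-\mathfrak f$.
\end{lemma}

\begin{proof}
Let $h:=w^\sharp+a\in L^2$ and $t\le T/2$. Let $\chi=\chi(r/t)$ be a cut-off equal to $1$ for $r\le t/4$ and to $0$ for $r\ge t/2$. Define
\[
\Xi:=\chi\,(r^{-3}-\Theta^\lambda),\qquad p:=\la\partial_tw,\Xi\ra-\la w,\partial_t\Xi\ra.
\]
We have $|\Xi|\lesssim r^{-3}(1+y)^{-2}$. Hence
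\begin{equation}\label{eq:p}
p=\frac{\rm d}{{\rm d}t}\la w,\Xi\ra+O(h),\qquad |\la w,\Xi\ra|\lesssim\lambda h.
\end{equation}
For $r>0$,
\[
\Box\Xi=-\chi\big(\partial_{tt}\Theta^\lambda+f'(W_\lambda)\Theta^\lambda\big)+O(t^{-5})\mathbf 1_{t/4\le r\le t/2}.
\]
Since $w$ vanishes on the axis, $p'=\la F,\Xi\ra-\la w,\Box\Xi\ra$ with no boundary term. The terms with $f'(W_\lambda)\Theta^\lambda$ cancel, and we find
\[
p'=\int_0^\infty\chi\,rF\ud r+\la\chi\,\partial_{tt}W_\lambda,\Theta^\lambda\ra-\la\chi N,\Theta^\lambda\ra+\la\chi w,\partial_{tt}\Theta^\lambda\ra+O(h/t).
\]
Removing $\chi$ from the first two terms costs $O(B+h/t)$. By \eqref{eq:dW}, \eqref{eq:norms} and \eqref{eq:N},
\begin{equation}\label{eq:dp}
p'=\mathfrak f+\kappa v+O(B+h/t).
\end{equation}
The last two terms have primitives in $L^2$, by Lemma~\ref{lem:reg}, \eqref{eq:Y} and Hardy's inequality. It remains to show that $p\in L^2(0,T_1)$.

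By \eqref{eq:X} and \eqref{eq:near}, $|w|\lesssim(\lambda+r)^{-3/2}$. Using this bound and $|w|\le w^\sharp/r$, we get $|\mathfrak f|+|v|+B\lesssim h/\lambda$. So $|p'|\lesssim h/\lambda$ by \eqref{eq:dp}. Thus $p(t)$ differs by $O(\cM h(t))$ from a smooth average of $p$ over $[t-\lambda(t),t+\lambda(t)]$. By \eqref{eq:p} and an integration by parts, this average is also $O(\cM h(t))$.
\end{proof}

\subsection{Extension to the whole space}
\begin{proof}[Proof that {\rm(iii)} implies {\rm(i)}]
Extend $\zeta_0$ by zero. For $s\in\bR$, let $\bar s$ be the point of $[0,T_1]$ closest to $s$. For $t\in[0,T_1]$ and $s=t+x$, put
\[
\zeta(t,x):=\zeta_0(s)+\int_{\bar s}^t\cT\wt F(t',|s-t'|)\ud t'.
\]
Then $|\zeta(t,x)|\le H(t+x)$, where $H:=|\zeta_0|+[\cT\wt F]\in L^2$. By dominated convergence, $\zeta\in C([0,T_1];L^2)$. By \eqref{eq:transport}, $\zeta$ represents a solution $\wt w$ of $\Box\wt w=\wt F$ with
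\[
(\wt w,\partial_t\wt w)\in C([0,T_1];\cE).
\]
By \eqref{eq:hed} and \eqref{eq:maj}, $\wt w\in L^{7/3}((0,T_1);L^{14/3})$.

We claim that $\wt w=w$ for $r<t\le T_1/2$. We have $\mathfrak f+\cT\wt F=r^2\wt F+\int_0^r\rho\wt F\ud\rho$. At such a point $(t_0,r_0)$, Lemma~\ref{lem:trace} therefore gives
\[
r_0^{-1}\partial_{r_0}(r_0^3\wt w)=\frac{\zeta(t_0,r_0)-\zeta(t_0,-r_0)}2=-\frac12\sum_\pm\int_0^{r_0}r^2F(t_\pm(r),r)\ud r-\frac12\iint_\triangle rF\ud r\ud t.
\]
Differentiating \eqref{eq:side} gives the same expression for $r_0^{-1}\partial_{r_0}(r_0^3w)$. This proves the claim.

Outside the cone the bubble is small in the Strichartz norm, because
\[
\|\mathbf 1_{r>t}W_\lambda\|_{L^{14/3}}^{7/3}\lesssim(\lambda/t)^{7/2}\,t^{-1}\le\lambda^3t^{-4}\in L^1(0,T).
\]
Choose $T_2\le T_1/2$ so that $\wt w$ and $\mathbf 1_{r>t}W_\lambda$ are small in $L^{7/3}((0,T_2);L^{14/3})$. By \eqref{eq:str} and the contraction principle, the problem
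\[
\Box w_1=\mathbf 1_{r>t}\big(f(W_\lambda+\wt w+w_1)-f(W_\lambda)\big),\qquad \bs w_1(T_2)=0,
\]
has a solution in this space, with $\bs w_1\in C([0,T_2];\cE)$. It vanishes for $r<t$, by finite speed of propagation.

Set $u:=W_\lambda+\wt w+w_1$. For $r<t$ we have $u=W_\lambda+w$, and for $r>t$ we have $\wt F=-\partial_{tt}W_\lambda$. In both regions,
\[
\Box u=\partial_{tt}W_\lambda+f(W_\lambda)+\wt F+\Box w_1=f(u).
\]
Thus $u$ solves \eqref{eq:nlw} on $(0,T_2]$. Since $\|\partial_tW_\lambda\|_{L^2}\lesssim|\lambda'|\to0$, the convergence \eqref{eq:bubble} holds, with $\bs u^*$ the value at $t=0$ of the pair associated with $\wt w+w_1$. The proof of Theorem~\ref{thm:main} is complete.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ex}]
Write $n=\sqrt m$, so that $\dot m^2/m=4\dot n^2$. If $n$ is bounded and $\dot n\in L^2({\rm d}t/t)$, then \eqref{eq:crit} reduces to the condition $\int_0m^6\frac{{\rm d}t}t<\infty$.

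(a) The integral condition is necessary by Theorem~\ref{thm:main}. For $n=(\lambda/t)^{1/4}$ we have $\int_0\dot n^2\frac{{\rm d}t}t\lesssim\int_0\dot n\frac{{\rm d}t}t<\infty$, so it is also sufficient.

(b) For $n=(\lambda/t)^{1/4}$ we have $|\dot n|\lesssim t^{\nu/4-\alpha}$, which is in $L^2({\rm d}t/t)$ if $\alpha<\nu/4$. Conversely, any function asymptotically equivalent to $n$ has total variation $\gtrsim t_j^{\nu/4-\alpha}$ on $I_j$, for large $j$. Condition \eqref{eq:crit} forces this variation to tend to $0$, so $\alpha<\nu/4$.
\end{proof}

\appendix
\section{Sign of the time delay}\label{sec:sign}
The integral below is a negative multiple of the derivative of the scattering phase of $L$, that is, of Wigner's time delay \cite{W}. We do not use this interpretation. The proof starts from the classical first-order factorization of the P\"oschl--Teller operator.

\begin{proposition}\label{prop:sign}
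Let $k>0$, and let $e\not\equiv0$ be a real regular radial solution of $Le=k^2e$. Then $\la Ue,e\ra>0$.
\end{proposition}

\begin{proof}
We use the variable $x=\log(r/\sqrt{15})$, and a prime denotes $\partial_x$. Put
\[
S:=\frac1{\cosh x},\qquad T:=\tanh x,\qquad K:=k^2r^2,\qquad \theta:=\frac4{4+K},\qquad \varrho:=S^5\theta.
\]
Then $r^2V=\frac{35}4S^2$ and $r^2U=(r^2V)'=-\frac{35}2S^2T$. Moreover,
\[
K'=2K,\qquad \theta'=-2\theta(1-\theta),\qquad \theta K=4(1-\theta),\qquad \varrho'=-(5T+2-2\theta)\varrho.
\]
Write $r^{3/2}e=S^{3/2}p$. The equation for $e$ becomes $-p''+3Tp'=(5S^2+K)p$. The function $h:=p'+Tp$ therefore satisfies
\[
h'=4Th-(4+K)p,\qquad h''=(3T+2-2\theta)h'-K(1+2\theta T)h.
\]
In particular, $h\not\equiv0$. As $r\to0$, we have $p,h=O(1)$, $h'=O(r^2)$ and $\varrho=O(r^5)$. As $r\to\infty$, we have $p=O(r)$, $h=O(r^2)$, $h'=O(r^3)$ and $\varrho=O(r^{-7})$. So the integrals below converge and all boundary terms vanish.

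We use the identities
\[
(S^5p^2)'=S^5(2ph-7Tp^2),\qquad (\varrho h^2)'=\varrho\big(2hh'-(5T+2-2\theta)h^2\big).
\]
They give
\begin{align*}
\la Ue,e\ra&=-\frac{35}2\int S^5Tp^2\ud x=-5\int S^5ph\ud x=\frac54\int\varrho\,(hh'-4Th^2)\ud x\\
&=\frac3{16}\int\varrho\Big(\frac{32}3(1-\theta)h^2-4hh'\Big)\ud x.
\end{align*}
Let
\[
\mathcal J:=\varrho\Big(\frac{h'^2}K-\frac\theta4hh'-(1-\theta)h^2\Big).
\]
The derivatives of its three terms, divided by $\varrho$, are respectively
\begin{gather*}
\frac{T-2\theta}Kh'^2-2(1+2\theta T)hh',\\
-\frac\theta4h'^2+\frac\theta2(T+1-\theta)hh'+(1-\theta)(1+2\theta T)h^2,\\
-2(1-\theta)hh'+(1-\theta)(5T+2-4\theta)h^2.
\end{gather*}
With $d:=1-T\in(0,2)$, we obtain
\begin{multline*}
\frac{32}3(1-\theta)h^2-4hh'-\frac{\mathcal J'}\varrho\\
=(1-\theta)\Big(\frac83+5d+2\theta+2\theta d\Big)h^2+\frac\theta2(2+\theta-7d)\,hh'+\frac{\theta(\theta+d)}{4(1-\theta)}h'^2.
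\end{multline*}
It remains to check that this quadratic form is positive definite. Since $\theta+d\ge\theta(1+d)$, it suffices to show that
\[
(2+\theta-7d)^2<4(1+d)\Big(\frac83+5d\Big)\qquad\text{for }0\le\theta\le1,\ 0\le d\le2.
\]
The left side minus the right side is a convex function of $d$. At $d=0$ the left side is at most $9$ and the right side is $32/3$. At $d=2$ the left side is at most $144$ and the right side is $152$.
\end{proof}

\end{document}
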